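\documentclass[twoside,12pt]{article}

\usepackage{amssymb,amsmath}

\newenvironment{proof}{\begin{trivlist}\item[]{\it
Proof.}}{\hfill$\square$\end{trivlist}}
\newenvironment{proofof}[1]{\begin{trivlist}\item[]{\it Proof of
#1.}}{\hfill$\square$\end{trivlist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\gr}{gr}
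\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{On infinitesimal invariants in characteristic 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field
$k$ of characteristic $2$, for example a special orthogonal or spin group,
and let $G_1$ be its first Frobenius kernel. The cohomology ring
$H^*(G_1,k)$ is determined in all degrees and for all root systems. It is
proved that, after untwisting, it has a good filtration in which every
self-dual dominant weight occurs exactly once, in a degree that is read off
from Kostant's cascade of orthogonal roots. The ring is identified with the
ring of $G_1$-invariant functions on the variety of square-zero elements of
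the Lie algebra. For simply connected $G$ it is shown to be Gorenstein, and
the degrees of a system of generators and relations are given. As an
application, the $G$-cohomology of the Frobenius twist of any module with a
good filtration is computed. This applies in particular to the coordinate
ring of several vectors under $SO(n)$.
\end{abstract}

\tableofcontents

\section{Preliminaries}
\subsection{The group}\label{group}
Throughout, $k$ is an algebraically closed field of characteristic $2$, and
$G$ is a connected reductive group over $k$ with Lie algebra $\g$. The
restricted structure $X\mapsto X^{[2]}$ of $\g$ is a quadratic map, whose
polar form is the Lie bracket. Its zero locus
$$\cN=\{X\in\g: X^{[2]}=0\},$$
taken as a reduced variety, is the {\it restricted null-cone}.

Fix a maximal torus $T$ with Lie algebra $\ft$ and root system $\Phi$, and a
set $\Phi^+$ of positive roots. Let $U$ and $U^-$ be the maximal unipotent
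subgroups belonging to $\Phi^+$ and $-\Phi^+$, and put $B^-=TU^-$. Write
$2\rho$ for the sum of the positive roots and $w_0$ for the longest element
of the Weyl group. For a dominant character $\lambda$ of $T$, the module
$\nabla(\lambda)=\ind_{B^-}^G\lambda$ has highest weight $\lambda$, and its
character is given by Weyl's formula. A {\it good filtration} is an
ascending filtration whose factors are of this form. The Frobenius twist of
a module $M$ is denoted by $M^{(1)}$. If the Frobenius kernel $G_1$ acts
trivially on $M$, then $M$ is the twist of a module $M^{(-1)}$. Our reference
for these notions is \cite{J}.

The {\it cascade} of $\Phi$ is defined recursively. If $\Phi$ is irreducible,
it consists of the highest root $\theta$ and the cascade of
$\Phi\cap\theta^\perp$. In general it is the union of the cascades of the
irreducible components. Denote its elements by $\beta_1,\dots,\beta_s$. They
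are mutually orthogonal, no sum or difference of two of them is a root, and
$w_0$ is the product of the corresponding reflections; see \cite{K}. In
particular, the root subgroups of the $\beta_i$ generate a vector group
$U_\fc$, and its Lie algebra
$$\fc=\g_{\beta_1}\oplus\dots\oplus\g_{\beta_s}$$
is contained in $\cN$.

Put $\lambda^*=-w_0\lambda$, and let $\Lambda$ be the monoid of those dominant
characters of $T$ that are {\it self-dual}, that is, satisfy
$\lambda^*=\lambda$. For $\lambda\in\Lambda$ we have
\begin{equation}\label{twolambda}
2\lambda=\sum_{i=1}^s\langle\lambda,\beta_i^\vee\rangle\beta_i,
\qquad\text{and we define}\qquad
|\lambda|=\sum_{i=1}^s\langle\lambda,\beta_i^\vee\rangle .
\end{equation}
We shall need the identity
\begin{equation}\label{tworho}
|2\rho|=|\Phi^+|+s.
\end{equation}
To see it, let $\Phi$ be irreducible. A positive root other than $\theta$
pairs with $\theta^\vee$ to $0$ or $1$, so
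$\langle2\rho,\theta^\vee\rangle=|\Phi^+\setminus\theta^\perp|+1$. The sum of
the roots in $\Phi^+\setminus\theta^\perp$ is orthogonal to
$\Phi\cap\theta^\perp$, so \eqref{tworho} follows by induction.

\subsection{Invariants and cohomology}\label{cohom}
Let $\fa$ be a finite dimensional restricted Lie algebra over $k$. Define a
derivation $d$ of degree $1$ on the polynomial ring $k[\fa]$ by
$$(d\phi)(X)=\phi\left(X^{[2]}\right)\qquad(\phi\in\fa^*).$$
Then $d^2=0$, and we put
$$H(\fa)=\ker d/\im d.$$
By the work of May \cite{M} and Priddy \cite{P}, this graded algebra is
naturally isomorphic to the restricted cohomology ring of $\fa$. (The
restricted enveloping algebra is a deformation of the exterior algebra, and
$(k[\fa],d)$ is its Koszul cochain complex.) In particular,
$$H\overset{\rm def}=H(\g)=H^*(G_1,k)$$
as graded $G$-algebras, and $G_1$ acts trivially on $H$.

The squares form a subalgebra $P$ of $k[\g]$ consisting of cocycles, and $H$
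is a finitely generated $P$-module. We identify the maximal spectrum of $P$
with $\g$, so that supports of $P$-modules are subsets of $\g$. Since
$(d\phi)^2=d(\phi\,d\phi)$, the support of $H$ lies in $\cN$. Every coboundary
vanishes on $\cN$, so restriction of cocycles gives a homomorphism
$H\to k[\cN]$.

Domokos and Frenkel \cite{DF,DF2} showed that the vector invariants of the
orthogonal groups in characteristic $2$ escape the description that holds in
all other characteristics. Invariants of $G$ can be taken in two steps, first
under $G_1$ and then under $G/G_1$. The derived functors of the first step
are modules over $H^*(G_1,k)$, and for this ring the usual description
breaks down as well. If the characteristic exceeds the Coxeter number,
then Friedlander and Parshall \cite{FP} and Andersen and Jantzen \cite{AJ}
identified it with the twisted coordinate ring of the nilpotent cone.
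Some smaller primes, mainly for groups of low rank, are also treated in
\cite{AJ}, and a quantum analogue at small odd roots of unity is computed in
\cite{BNPP}. It is an old question whether $H^*(G_1,k)^{(-1)}$ always has a
good filtration; see \cite[II.12]{J}. In characteristic $2$, which is bad for
every irreducible root system outside type $A$, the variety underlying the
ring is known to be $\cN$ \cite{J1}, and the components of degree $1$ and $2$
were found by Jantzen \cite{J2} and Wright \cite{W}. We shall see that in
characteristic $2$ the whole ring has a uniform description of its own. Odd
primes, and coefficient modules on which $G_1$ acts non-trivially, are not
treated here.

\section{The cohomology ring}\label{ring}
If $G$ is semisimple and simply connected, then $\Lambda$ is freely generated
by the sums $\lambda_1,\dots,\lambda_s$ of the orbits of
$\lambda\mapsto\lambda^*$ on the fundamental weights.

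\begin{theorem}\label{main}
Let $G$ be a connected reductive group in characteristic $2$.
\begin{itemize}
\item[(i)] For every $i$, the module $H^i(G_1,k)^{(-1)}$ has a good
filtration. Its factors are the $\nabla(\lambda)$ with $\lambda\in\Lambda$ and
$|\lambda|=i$, each occurring once.

\item[(ii)] Restriction of cocycles is an isomorphism of graded $G$-algebras
$$H^*(G_1,k)\cong k[\cN]^{G_1},$$
where linear forms on $\g$ have degree $1$.

\item[(iii)] If $G$ is semisimple and simply connected, then $H^*(G_1,k)$ is a
Gorenstein ring of dimension $|\Phi^+|+s$. It has a presentation with
$\dim\nabla(\lambda_j)$ generators of degree $|\lambda_j|$ for $j=1,\dots,s$,
and with relations in the degrees $|\lambda_j|+|\lambda_l|$.
\end{itemize}
\end{theorem}

When $w_0=-1$, statement (i) says that every dominant weight occurs exactly
once. In characteristic zero, algebras with this property are called model
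algebras. McGovern \cite{McG} and Adams, Huang and Vogan \cite{AHV} found
such algebras among the function rings of nilpotent orbits.

Let $\cZ$ be the closure of $\Ad(U^-)\fc$. It is an irreducible $T$-stable
cone contained in $\cN$. We shall deduce Theorem~\ref{main} from the
following statement, which is proved in Section~\ref{restriction}.

\begin{theorem}\label{detect}
The restriction map $H\to k[\cZ]$ is injective.
\end{theorem}

In the rest of this section we estimate the image of this map from above and
from below. The estimates are stated so that they can also be used in the
proof of Theorem~\ref{detect}.

\subsection{The upper bound}
The {\it height} of a weight is
$\hgt\lambda=\sum_{\alpha\in\Phi^+}\langle\lambda,\alpha^\vee\rangle$. For a
$G$-module $M$, let $M_{\leq h}$ be the largest submodule all of whose weights
have height at most $h$, and put $\gr M=\bigoplus_hM_{\leq h}/M_{\leq h-1}$.
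Grosshans \cite{G} proved that for a commutative $G$-algebra $A$ there is a
natural embedding of $G$-algebras
\begin{equation}\label{hull}
\gr A\hookrightarrow\ind_{B^-}^G\left(A^U\right),
\end{equation}
where $B^-$ acts on $A^U$ through $T$. The $h$th component of $\gr A$ is
mapped into the part induced from the weights of height $h$. Consider the
algebra
$$\cM=\ind_{B^-}^Gk[\Lambda]=\bigoplus_{\lambda\in\Lambda}\nabla(\lambda),$$
graded by giving $\nabla(\lambda)$ the degree $|\lambda|$, and put
$$m_h=\sum_{\lambda\in\Lambda,\ \hgt\lambda\leq h}\dim\nabla(\lambda).$$

\begin{proposition}\label{upper}
Assume that $\cZ$ is $G$-stable, and let $A$ be a graded $G$-subalgebra of
$\left(k[\cZ]^{G_1}\right)^{(-1)}$. Then $\gr A$ embeds into $\cM$ as a graded
$G$-algebra, and $\dim A_{\leq h}\leq m_h$ for all $h$.
\end{proposition}

\begin{proof}
A $U^-$-invariant function on $\cZ$ is determined by its restriction to $\fc$.
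The monomial on $\fc$ with exponents $n_1,\dots,n_s$ has weight
$-\sum n_i\beta_i$, and these weights are distinct. So restriction identifies
$A^{U^-}$ with an algebra spanned by monomials. Before untwisting, the weight
of such a monomial is $-2\lambda$, where $\lambda$ is a dominant character of
$T$. Since $\lambda$ lies in the span of the $\beta_i$, it is self-dual, and by
\eqref{twolambda} the degree of the monomial is $|\lambda|$. Applying a
representative of $w_0$, we see that $A^U$ is a graded $T$-subalgebra of
$k[\Lambda]$. Now use \eqref{hull}.
\end{proof}

For a graded algebra, $H^i_+$ will denote local cohomology with respect to the
ideal of elements of positive degree.

\begin{lemma}\label{model}
Let $G$ be semisimple and simply connected. Then $\cM$ is Gorenstein of
dimension $|\Phi^+|+s$, and $H^i_+(\cM)_j=0$ whenever $i+j>0$.
\end{lemma}

\begin{proof}
Let $\mathcal L(\lambda)$ be the line bundle on $G/B^-$ belonging to
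$\lambda$, and let $E$ be the total space of
$\bigoplus_j\mathcal L(-\lambda_j)$. Then $\cM$ is the algebra of regular
functions on $E$. The $\mathcal L(\lambda_j)$ are globally generated, so
$E\to\operatorname{Spec}\cM$ is proper, and the preimage of the vertex is the
zero section. By Kempf's vanishing theorem, the structure sheaf of $E$ has no
higher cohomology. Hence $H^i_+(\cM)$ is the local cohomology of $E$ along the
zero section, that is,
$$H^i_+(\cM)=\bigoplus_{\lambda\in\rho+\Lambda}
H^{i-s}\left(G/B^-,\mathcal L(-\lambda)\right),$$
where the summand belonging to $\lambda$ has degree $-|\lambda|$. By Serre
duality, this summand is dual to
$H^{|\Phi^+|+s-i}(G/B^-,\mathcal L(\lambda-2\rho))$. If $\lambda-2\rho$ is not
dominant, then it pairs to $-1$ with a simple coroot, and all of its
cohomology vanishes. Otherwise Kempf's theorem applies. So $H^i_+(\cM)$ is
non-zero only for $i=|\Phi^+|+s$, and then its graded dual is a free
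$\cM$-module on one generator of degree $|2\rho|$. The lemma follows from
\eqref{tworho}.
\end{proof}

\subsection{The lower bound}
The complex $(k[\g],d)$ is the leading term of a complex that is easier to
understand. Let $G$ act on $k[G]$ by conjugation, and define
$$(\iota f)(g)=f\left(g^{-1}\right),\qquad \partial=1+\iota.$$
Then $\partial^2=0$. For any space $M$ with an involution $\iota$, write
$\hat H(M)=\ker\partial/\im\partial$ for its Tate cohomology. The space
$\cT=\hat H(k[G])$ is a $G$-algebra, since $\im\partial$ is an ideal in the
subalgebra $\ker\partial$. We use the fact, familiar from the construction of
Steenrod squares, that $v\mapsto v\otimes v$ induces a semi-linear bijection
$M\to\hat H(M\otimes M)$ when $\iota$ is the flip.

\begin{proposition}\label{tate}
The algebra $\cT$ is a domain. For each $h$, it has a $G$-submodule $\cT_h$ of
dimension $m_h$ whose weights have height at most $2h$.
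\end{proposition}

\begin{proof}
Let $F_h=k[G]_{\leq h}$, formed with respect to right translation. By the
theorem of Donkin and Koppinen \cite[II.4.20]{J}, there is an isomorphism of
$G\times G$-modules
$$Q_h\overset{\rm def}=F_h/F_{h-1}\cong
\bigoplus_{\hgt\lambda=h}\nabla(\lambda^*)\otimes\nabla(\lambda),$$
where $\lambda$ is dominant. Left translation gives the same filtration, so
$F_h$ is stable under $\iota$. There are no non-zero homomorphisms between
different summands of $Q_h$, and each summand has only scalar endomorphisms.
Therefore $\iota$ interchanges the summands belonging to $\lambda$ and
$\lambda^*$. For $\lambda=\lambda^*$ it acts as a multiple of the flip, and the
scalar is $1$ because its square is $1$. Thus
\begin{equation}\label{layers}
\hat H(Q_h)\cong
\bigoplus_{\lambda\in\Lambda,\ \hgt\lambda=h}\nabla(\lambda)^{(1)}.
\end{equation}

We show that these layers do not cancel. The reflections in the $\beta_i$ have
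commuting representatives of order $2$, so $w_0$ has a representative $\dot w$
with $\dot w^2=1$. Let $S\leq T$ be the torus generated by the images of the
$\beta_i^\vee$. It is inverted by $w_0$, so every element in the image of
$$\tau:U\times S\to G,\qquad (u,t)\mapsto u\dot wtu^{-1}$$
is its own inverse. Hence $\tau^*$ vanishes on $\im\partial$.

The sum of the positive coroots is a cocharacter of $S$, so we may speak of
the height of a character of $S$. For $f\in F_h$, the function $\tau^*f$
involves only characters of height at most $h$. Taking the part of height $h$
gives a $U$-equivariant map
$$\tau_h:\hat H(Q_h)\to k[U\times S].$$
By \eqref{layers}, the $U$-invariants of $\hat H(Q_h)$ are spanned by the
classes of the matrix coefficients $f_\lambda$, for $\lambda\in\Lambda$ of
height $h$, that are given on the big cell by
$f_\lambda(u\dot wtu')=\lambda(t)$ for $u,u'\in U$ and $t\in T$. By
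\eqref{twolambda}, their images are distinct characters of $S$. So $\tau_h$ is
injective on $U$-invariants, and hence injective.

Suppose that $f\in F_h$ satisfies $\partial f=0$ and $\tau^*f=0$. By what we
have just proved, $f\in\partial F_h+F_{h-1}$. Induction on $h$ gives
$f\in\partial F_h$. Thus $\tau^*$ embeds each $\cT_h=\hat H(F_h)$ into
$k[U\times S]$. It follows that $\cT$ is the union of the $\cT_h$ and is a
domain. Since $\cT_{h-1}\to\cT_h$ is injective, the long exact sequence of Tate
cohomology gives $\cT_h/\cT_{h-1}\cong\hat H(Q_h)$. Now \eqref{layers}
completes the proof.
\end{proof}

\begin{proposition}\label{lower}
Assume that $\cZ$ is $G$-stable and that the kernel $K$ of $H\to k[\cZ]$ is
finite dimensional. Then $A=(H/K)^{(-1)}$ satisfies
$$\dim A_{\leq h}\geq m_h-\dim K\qquad\text{for all }h.$$
\end{proposition}

\begin{proof}
Filter $k[G]$ by the powers of the ideal $\fm$ of the identity element, and
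give subquotients the induced filtration. We write $\ini$ for the associated
graded space, so $\ini k[G]=k[\g]$.

Embed $G$ into some $SL(N)$. The entries of the matrix $\xi=g-1$ generate
$\fm$, and $\partial\xi\equiv\xi^2$ modulo $\fm^3$. Moreover,
$$\partial(ff')=(\partial f)f'+f(\partial f')+(\partial f)(\partial f').$$
Hence $\partial\fm^j\subseteq\fm^{j+1}$, and the induced map
$\fm^j/\fm^{j+1}\to\fm^{j+1}/\fm^{j+2}$ is $d$. Putting $R=\ker\partial$ and
$I=\im\partial$, we get
$$\im d\subseteq\ini I\subseteq\ini R\subseteq\ker d.$$
All elements of $U_\fc$ have square $1$, so $I$ vanishes on every conjugate of
$U_\fc$. Consequently, $\ini I$ vanishes on every conjugate of $\fc$, and thus
on $\cZ$. Restriction to $\cZ$ therefore defines a $G$-module homomorphism
\begin{equation}\label{compare}
\ini\cT=\ini R/\ini I\to H/K,
\end{equation}
whose kernel is a subquotient of $K$.

The filtration of $\cT$ is separated. Indeed, $R$ is the ring of invariants of
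a group of order at most $2$, so it is noetherian and $k[G]$ is finite over it.
The only maximal ideal lying over $\fn=\fm\cap R$ is $\fm$. By the Artin--Rees
lemma, each power of $\fn$ contains $R\cap\fm^j$ for large $j$. Since
$I\subseteq\fn$ and $R/I$ is a domain, Krull's intersection theorem applies.

It follows that $\ini\cT_h$ is a submodule of $\ini\cT$ with the same character
as $\cT_h$. Its image under \eqref{compare} has dimension at least
$m_h-\dim K$, and after untwisting it lies in $A_{\leq h}$.
\end{proof}

\begin{proofof}{Theorem~\ref{main}, assuming Theorem~\ref{detect}}
If a polynomial $f$ vanishes on $\cZ$, then the cocycle $f^2$ is a coboundary,
so $f$ vanishes on $\cN$. Hence $\cZ=\cN$, and this is $G$-stable. We have
$$A=H^{(-1)}\subseteq A'=\left(k[\cN]^{G_1}\right)^{(-1)}.$$
Propositions~\ref{upper} and \ref{lower} give
$m_h\leq\dim A_{\leq h}\leq\dim A'_{\leq h}\leq m_h$ for all $h$. So $A=A'$ and
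$\gr A=\cM$, which proves (i) and (ii).

In the situation of (iii), the algebra $\cM$ is generated by
$\nabla(\lambda_1),\dots,\nabla(\lambda_s)$, subject to quadratic relations.
This is a theorem of Kempf and Ramanathan \cite{KR}; see also
\cite[Section 3.5]{BK}. By Lemma~\ref{model}, $\cM$ is Gorenstein of dimension
$|\Phi^+|+s$. The filtration of $A$ is finite in each degree, so generators,
relations and a free resolution of $\gr A$ lift to $A$. This proves (iii).
\end{proofof}

\section{Restriction to the null-cone}\label{restriction}
We prove Theorem~\ref{detect} by induction on the semisimple rank. Near a
root vector $e$, passing to the homology of $\operatorname{ad}e$ reduces the
problem to a smaller Lie algebra; this is an analogue of the construction of
Duflo and Serganova \cite{DS} for Lie superalgebras. At the origin we use a
local cohomology spectral sequence of the kind introduced for finite groups by
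Greenlees \cite{Gr}.

\subsection{A lemma on tori}
A restricted Lie algebra is called a {\it torus} if it is the Lie algebra of an
algebraic torus. Restricted subalgebras and quotients of tori are tori.

\begin{lemma}\label{tori}
Let $\varphi:\fa\to\fb$ be a homomorphism of restricted Lie algebras. Assume
that $\varphi(\fa)$ is an ideal, and that $\ker\varphi$ and
$\fb/\varphi(\fa)$ are tori. Then $H(\fb)\to H(\fa)$ is injective.
\end{lemma}

\begin{proof}
Restricted modules over a torus are semisimple. The Hochschild--Serre spectral
sequences therefore give $H(\fb)\cong H(\varphi(\fa))^{\fb}$ and
$H(\varphi(\fa))\cong H(\fa)$.
\end{proof}

\subsection{Root vectors}\label{roots}
In this subsection $G$ is simple and simply connected. Let $e_\alpha$ and
$h_\alpha$ be the root vectors and coroots coming from a Chevalley basis.
Since $G$ is simply connected, all the $h_\alpha$ are non-zero in $\g$.

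Let $\beta$ be either the highest root, or the highest short root in type $B$,
$C$ or $F$. Put $e=e_\beta$. The coroot $\beta^\vee$ defines a grading
$\g=\g_{-2}\oplus\dots\oplus\g_2$. Let $\Phi_0$ be the set of roots orthogonal
to $\beta$, and let
$$\Gamma=\{\gamma\in\Phi_0:\beta+\gamma\in\Phi\}.$$
This set is empty if and only if $\beta$ is long. The $\beta$-strings of the
roots other than $\pm\beta$ have at most three elements. Those with three
elements are $\{\gamma-\beta,\gamma,\gamma+\beta\}$ for $\gamma\in\Gamma$, and
their end points are long. Over $\mathbb Z$ we have
$$[e,e_{\gamma-\beta}]=\pm e_\gamma,\qquad
[e,e_\gamma]=\pm2e_{\gamma+\beta}\qquad(\gamma\in\Gamma),$$
and the structure constants along strings with two elements are $\pm1$.

Over $k$, therefore, $\operatorname{ad}e$ is injective on $\g_{<0}$, and
$\g_{\geq0}$ normalizes the line $ke$. The subspace
$$\fj=ke+[e,\g]=ke\oplus[e,\g_{<0}]
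=ke\oplus\g_1\oplus kh_\beta\oplus\bigoplus_{\gamma\in\Gamma}ke_\gamma$$
is an ideal of $\g_{\geq0}$ by the Jacobi identity. It is a restricted ideal,
being spanned by root vectors and $h_\beta$, and it commutes with $e$. Put
$$\fq=\g_{\geq0}/\fj,\qquad \hat\fq=\fq\ltimes ke.$$
Here $\fq$ acts on $ke$ by the linear form $\chi$ given by $[Y,e]=\chi(Y)e$,
and in $\hat\fq$ we have $(Y+xe)^{[2]}=Y^{[2]}+x\chi(Y)e$.

Let $\fl$ be the span of the $e_\delta$ and $h_\delta$ with $\delta\in\Phi_0$.
It is the Lie algebra of the derived group $L$ of a proper Levi subgroup, and
$L$ is semisimple and simply connected. Form the direct sum of restricted Lie
algebras
$$\fs=\fl\oplus ke,\qquad\text{so that}\qquad H(\fs)=H(\fl)[x],$$
where $x$ is the coordinate on $ke$. Define a linear map
$\psi:\fs\to\g_{\geq0}$ by
$$\psi(e_\gamma)=e_\gamma+e_{\gamma+\beta}\qquad(\gamma\in\Gamma),$$
letting it be the inclusion on $e$, on the $h_\delta$ and on the remaining root
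vectors. For long $\beta$, it is just the inclusion.

\begin{lemma}\label{psi}
The map $\psi$ is a homomorphism of restricted Lie algebras. The homomorphism
$\bar\psi:\fs\to\hat\fq$ that fixes $e$ and is induced by $\psi$ on $\fl$ gives
an injection $H(\hat\fq)\to H(\fs)$.
\end{lemma}

\begin{proof}
On the integral form of $\fl$, the map $D=\frac12\operatorname{ad}e$ has
integral values, and these lie in the abelian subalgebra $\g_2$. Since
$D[X,X']=[DX,X']+[X,DX']$, the map $1+D$ preserves brackets. Its reduction
modulo $2$ is $\psi|_\fl$. Also, $\psi(\fl)$ commutes with $e$. Compatibility
with the restricted structure can be checked on a basis. The only case to
consider is $\psi(e_\gamma)^{[2]}=[e_\gamma,e_{\gamma+\beta}]$, which is zero
because $2\gamma+\beta$ is not a root.

The images under $\bar\psi$ of $e$ and of the root vectors of $\fl$ are $e$, the
$e_\delta$ with $\delta\in\Phi_0\setminus\Gamma$, and the $e_{\gamma+\beta}$ with
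$\gamma\in\Gamma$. They form a basis of $\hat\fq$ modulo the image of $\ft$. So
the kernel of $\bar\psi$ lies in $\ft$. Its image is a subalgebra normalized by
$\ft$, hence an ideal, and its cokernel is a quotient of $\ft$. Apply
Lemma~\ref{tori}.
\end{proof}

Let $N\leq U^-$ be the product of the root subgroups belonging to $\g_{<0}$.
The morphism
$$a:N\times\fs\to\g,\qquad (u,X)\mapsto\Ad(u)\psi(X)$$
is a homomorphism of restricted Lie algebras for each fixed $u$. So
$a^*:k[\g]\to k[N]\otimes k[\fs]$ commutes with $d$, where $d$ is zero on
$k[N]$.

\begin{proposition}\label{local}
The point $e$ is not in the support of the kernel of
$a^*:H\to k[N]\otimes H(\fs)$.
\end{proposition}

\begin{proof}
Let $\alpha$ run through the roots of $\g_{<0}$. Choose a basis of $\g$
consisting of $e$, the $e_\alpha$, the $[e,e_\alpha]$, and further root vectors
and elements of $\ft$. Denote the corresponding coordinates by $x$, $w_\alpha$,
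$y_\alpha$ and $z_i$. On $\g_{\geq0}=\{w=0\}$, the $z_i$ are the pull-backs of
coordinates on $\fq$. Grade the ring $C=k[x^{\pm1},w,y,z]$ by the total degree in
the variables other than $x$, and call this degree the {\it order}.

We have $(xe+X')^{[2]}=x[e,X']+X'^{[2]}$. Hence $d=d_0+d_1+d_2$ on $C$, where
$d_r$ raises the order by $r$, and
$$d_0=x\sum_\alpha w_\alpha\frac{\partial}{\partial y_\alpha}.$$
By the K\"unneth formula, the $d_0$-cocycles form the direct sum of
$$E=k\left[x^{\pm1},z_i,y_\alpha^2\right]$$
and the $d_0$-coboundaries. The latter lie in the ideal $(w)$. This ideal is
stable under each $d_r$, since $\g_{\geq0}$ is a restricted subalgebra. Modulo
$(w)$, the derivation $d_1$ acts on the $z_i$ as the differential of $k[\fq]$,
sends $x$ to $x\chi$, and kills the $y_\alpha^2$. So it induces a differential
on $E\subseteq C/(w)$, whose cohomology is
$$H(\hat\fq)\left[x^{-2}\right]\otimes k\left[y_\alpha^2\right].$$

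Let $t_\alpha$ be the coordinates on $N$ given by the root subgroups. Define the
order on $k[N]\otimes k[\fs]$ in the same way, as the total degree in the
variables other than $x$. The differential of this complex raises the order by
exactly $1$. Up to terms of order at least $2$,
$$a(u,xe+X)=xe+x\sum_\alpha t_\alpha[e,e_\alpha]+\psi(X)\qquad(X\in\fl).$$
So $a^*$ does not lower the order, and its order-preserving part $a_0^*$ is the
substitution
$$x\mapsto x,\qquad w_\alpha\mapsto0,\qquad
y_\alpha\mapsto xt_\alpha+y_\alpha\circ\psi,\qquad z_i\mapsto z_i\circ\psi.$$
It restricts to a map of complexes $E\to k[N]\otimes k[\fs][x^{-1}]$. This map is
injective on cohomology. Indeed, on $H(\hat\fq)$ it is the injection of
Lemma~\ref{psi}, and it sends $y_\alpha^2$ to $x^2t_\alpha^2$ plus an element of
$H(\fs)$.

Now let $c=c_r+c_{r+1}+\cdots\in k[\g]$ be a cocycle, decomposed according to
order, such that $a^*c$ is a coboundary. We claim that for some $l$, the cocycle
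$x^{2l}c$ is cohomologous in $k[\g]$ to one all of whose terms have order
greater than $r$. We have $d_0c_r=0$ and $d_1c_r=d_0c_{r+1}\in(w)$. So the
residue of $c_r$ modulo $(w)$ is a cocycle of $E$. Its image $a_0^*c_r$ is a
homogeneous component of $a^*c$, and hence a coboundary. By the injectivity just
proved, $c_r\equiv d_1b$ modulo $(w)$ for some $b\in E$ of order $r-1$. Since
$d_0b=0$, the cocycle $c+db$ has no terms of order less than $r$. Its component
of order $r$ is a $d_0$-cocycle lying in $(w)$, so it equals $d_0b'$ for some
$b'\in C$ of order $r$. All terms of $c+db+db'$ have order greater than $r$.
Multiplying by an even power of $x$ clears the denominators and proves the
claim.

The new cocycle again represents an element of the kernel, so the claim can be
iterated. Let $\mathfrak p$ be the maximal ideal of $P$ belonging to $e$. It
contains the squares of all coordinates except $x$. Thus, for any $j$, the
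polynomials all of whose terms have sufficiently large order lie in
$\mathfrak p^jk[\g]$. By the Artin--Rees lemma, the cocycles all of whose terms
have sufficiently large order lie in $\mathfrak p^j\ker d$. Since
$x^2\notin\mathfrak p$, the class of $c$ lies in $\mathfrak p^jH_{\mathfrak p}$
for every $j$. By Krull's intersection theorem, it is zero in
$H_{\mathfrak p}$.
\end{proof}

\subsection{The induction}

\begin{proofof}{Theorem~\ref{detect}}
The statement is trivial when $G$ is a torus. It passes to direct products by
the K\"unneth formula. By Lemma~\ref{tori}, it passes from the simply connected
cover of the derived group of $G$ to $G$ itself. So we may assume that $G$ is
simple and simply connected, and that the theorem holds in smaller semisimple
rank. Let $K$ be the kernel of $H\to k[\cZ]$.

\smallskip

{\it Step 1: $K$ and $\cZ$ are $G$-stable.}
Let $\beta$ be as in Subsection~\ref{roots}. By induction, $H(\fl)$ embeds into
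the coordinate ring of an irreducible variety, so $H(\fs)$ is a domain. Replacing
$N$ by $G$ in the definition of $a$ gives a homomorphism
$H\to k[G]\otimes H(\fs)$. Its kernel $K_\beta$ is a $G$-stable prime ideal
contained in $\ker a^*$. By Proposition~\ref{local}, each element of $\ker a^*$
is annihilated by some $f^2$ with $f(e_\beta)\neq0$. The class of $f^2$ is not in
$K_\beta$, because coboundaries of $k[\fs]$ vanish at $e_\beta$. Hence
$\ker a^*=K_\beta$.

Take for $\beta$ the highest root $\theta$. Then $U^-=N(U^-\cap L)$, the group
$L$ fixes $e_\theta$, and $\fc=ke_\theta\oplus(\fc\cap\fl)$, where the second
summand belongs to the cascade of $L$. The induction hypothesis for $L$ shows
that $K=\ker a^*=K_\theta$. So $K$ is $G$-stable. A polynomial $f$ vanishes on
$\cZ$ if and only if the class of $f^2$ lies in $K$. Thus $\cZ$ is $G$-stable as
well.

\smallskip

{\it Step 2: $K$ is finite dimensional.}
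The support $\Sigma$ of $K$ is a closed $G$-stable cone in $\cN$, and
$e_\theta\notin\Sigma$ by Proposition~\ref{local}. Suppose that $\Sigma$ contains
a non-zero point. By Borel's fixed point theorem, it contains a line stable under
$TU$. As $\ft\cap\cN=\{0\}$, this line is $\g_\beta$ for a dominant root
$\beta\neq\theta$. So $\beta$ is the highest short root. In type $G_2$ the line
$\g_\beta$ is not $U$-stable, since $[e_\alpha,e_\beta]=\pm3e_{\alpha+\beta}$ for
the short simple root $\alpha$. Hence the type is $B$, $C$ or $F$, and $K_\beta$
is defined.

The point $e_\beta$ lies in the support of $K$ but not in that of $K_\beta$, so
there is an element of $K$ outside $K_\beta$. Its annihilator is contained in the
prime ideal $K_\beta$. Therefore $\Sigma$ contains the support of $H/K_\beta$.
Choose $\gamma\in\Gamma$. Coboundaries of $k[\fs]$ vanish at $e_\gamma$, so the
support of $H/K_\beta$ contains $\psi(e_\gamma)=e_\gamma+e_{\gamma+\beta}$. Being
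closed and $T$-stable, $\Sigma$ then contains $e_{\gamma+\beta}$. But this is a
long root vector, and hence conjugate to $e_\theta$, a contradiction. So
$\Sigma\subseteq\{0\}$, and $K$ is finite dimensional.

\smallskip

{\it Step 3: $H^i_+(H)_j=0$ whenever $i\geq2$ and $i+j>0$.}
Put $A=(H/K)^{(-1)}$. By Steps 1 and 2, Propositions~\ref{upper} and \ref{lower}
apply. They show that $\gr A$ is a subalgebra of finite codimension in $\cM$. In
particular it is finitely generated. Finite dimensional modules do not affect
local cohomology in degrees $i\geq2$, so in these degrees
$$H^i_+(H)=H^i_+(A),\qquad H^i_+(\gr A)=H^i_+(\cM).$$
Moreover, $\dim H^i_+(A)_j\leq\dim H^i_+(\gr A)_j$. This is the usual
semicontinuity: write $\gr A$ as a quotient of a bigraded polynomial ring, lift a
free resolution of $\gr A$ to a filtered one of $A$, and apply graded local
duality. Now use Lemma~\ref{model}.

\smallskip

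{\it Step 4: $K=0$.}
Tensor the complex $(k[\g],d)$ over $P$ with the \v Cech complex that computes
local cohomology at the origin. We get a double complex with finitely many
columns, indexed by the \v Cech degree $i$ and the polynomial degree $j$. The
local cohomology of $k[\g]$ is concentrated in $i=\dim\g$ and $j\leq-\dim\g$. So
the total complex has no cohomology in positive degrees.

Taking the cohomology of $d$ first gives a spectral sequence with
$E_2^{i,j}=H^i_+(H)_j$. The differentials leaving the position $(0,j)$ go to the
positions $(i,j+1-i)$ with $i\geq2$. For $j\geq0$ these are zero by Step 3, and
no differential arrives at $(0,j)$. Hence $H^0_+(H)_j=0$ for $j>0$. By Step 2 we
have $K\subseteq H^0_+(H)$, and $K$ contains no non-zero constant. So $K=0$.
\end{proofof}

\section{Two applications}
\subsection{The orthogonal groups and the other types}\label{examples}
Let $SO(n)$, $n\geq3$, be the identity component of the group of a
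non-degenerate quadratic form $q$ on $V=k^n$, as in \cite{DF}. Put $\nu=[n/2]$,
and write weights as $\lambda=a_1\epsilon_1+\dots+a_\nu\epsilon_\nu$ in the
standard way. The cascade consists of the roots
$\epsilon_{2i-1}\pm\epsilon_{2i}$ with $2i\leq\nu$, together with $\epsilon_\nu$
when $n\equiv3\pmod4$. All dominant weights are self-dual, unless
$n\equiv2\pmod4$, when the condition is $a_\nu=0$. Theorem~\ref{main} takes the
following form.

\begin{corollary}
Let $G$ be $SO(n)$ or $Spin(n)$. Then $H^i(G_1,k)^{(-1)}$ has a good filtration
with one factor $\nabla(\lambda)$ for each self-dual dominant weight $\lambda$ of
$G$ such that
$$2(a_1+a_3+a_5+\cdots)=i.$$
In particular, the cohomology of $SO(n)_1$ vanishes in odd degrees.
\end{corollary}

For example, if $G=SO(n)$ and $n\geq5$, then the factors in degree $2$ are
$\nabla(\epsilon_1+\epsilon_2)$ and $\nabla(\epsilon_1)$. The second one has no
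counterpart in large characteristic. It comes from the quadratic form itself: for
even $n$, it is represented by the cocycles $X\mapsto q(Xv)$ with $v\in V$.

For the symplectic and the exceptional groups, the degrees $|\lambda_j|$ in
Theorem~\ref{main}(iii) are as follows. The fundamental weights are numbered as
in Bourbaki's tables.
$$\begin{array}{c|l|l}
&\lambda_1,\dots,\lambda_s&|\lambda_1|,\dots,|\lambda_s|\\ \hline
C_l&\omega_1,\dots,\omega_l&1,2,\dots,l\\
G_2&\omega_1,\omega_2&2,2\\
F_4&\omega_1,\dots,\omega_4&2,6,4,2\\
E_6&\omega_2,\ \omega_1+\omega_6,\ \omega_4,\ \omega_3+\omega_5&2,4,6,8\\
E_7&\omega_1,\dots,\omega_7&2,5,6,8,7,4,3\\
E_8&\omega_1,\dots,\omega_8&4,8,10,14,12,8,6,2
\end{array}$$
As a check, recall that in characteristic $2$ the Lie algebra of $G_2$ is
$\mathfrak{sl}(4)$ modulo its centre, so the two have the same cohomology. In
degrees $2$ and $4$, the theorem gives the dimensions $7+14$ and $27+64+77$ for
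$G_2$, and $6+15$ and $20+64+84$ for $SL(4)$. Both come to $21$ and $168$.

\subsection{Twisted coefficients}

\begin{corollary}\label{twisted}
If the $G$-module $M$ has a good filtration, then
$$H^i\left(G,M^{(1)}\right)\cong\left(H^i(G_1,k)^{(-1)}\otimes M\right)^G.$$
The dimension of this space is the number of factors $\nabla(\lambda)$ of $M$
with $\lambda\in\Lambda$ and $|\lambda|=i$. In particular,
$H^*(G,\nabla(\lambda)^{(1)})$ is zero if $\lambda$ is not self-dual, and
otherwise it is one-dimensional and concentrated in degree $|\lambda|$.
\end{corollary}

\begin{proof}
The group $H^j(G,\nabla(\lambda)\otimes\nabla(\mu))$ is $k$ if $j=0$ and
$\mu=\lambda^*$, and is zero otherwise \cite[II.4.13]{J}. By
Theorem~\ref{main}(i), the Hochschild--Serre spectral sequence
$$H^j\left(G,H^i(G_1,k)^{(-1)}\otimes M\right)\Rightarrow
H^{i+j}\left(G,M^{(1)}\right)$$
is therefore concentrated in $j=0$, and its terms have the stated dimensions.
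\end{proof}

This applies to the ring $R=k[V^m]$ studied in \cite{DF}. Indeed, the smooth
projective quadric $q=0$ is a flag variety of $G=SO(n)$, so
$k[V]/(q)=\bigoplus_j\nabla(j\epsilon_1)$. Thus $k[V]$ has a good filtration, and
so does its tensor power $R$ \cite[II.4.21]{J}. The subring of squares in $R$ is
$R^{(1)}$. By Corollary~\ref{twisted} and Theorem~\ref{main}(ii), its entire
cohomology ring is again a ring of invariants:
$$H^*\left(SO(n),R^{(1)}\right)\cong
\left(k[\cN]\otimes R^{(1)}\right)^{SO(n)}.$$
The cohomological degree on the left is the degree in the square-zero element on
the right. In degree $0$ we recover the squares of the vector invariants of
\cite{DF}.

\end{document}
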